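# The critical exponent and the lifespan for semilinear wave equations with scale-invariant mass and dissipation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $u_{tt}-\Delta u+b(t)u_t+m(t)u=|u|^p$ when $tb(t)\to\mu$ and $t^2m(t)\to m_0$. We prove the conjecture that the critical exponent is the larger of a shifted Strauss exponent and a shifted Fujita exponent. The result holds in every dimension, without symmetry assumptions and without any rate of convergence of the coefficients. For exactly scale-invariant coefficients we also determine the order of the lifespan. For $b=m=0$ this includes the sharp lower bound at the Strauss exponent in all dimensions.

## 1. Introduction

Consider, for $t>0$, $x\in\mathbb R^n$, $n\ge1$ and $p>1$,

$$u_{tt}-\Delta u+b(t)u_t+m(t)u=(1+t)^\alpha|u|^p,\qquad (u,u_t)|_{t=0}=\varepsilon(u_0,u_1),\tag{1}$$

with real $u_0,u_1\in C_c^\infty(\{|x|<R\})$. The coefficients are real and smooth, and for all $i\ge0$

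$$|b^{(i)}|\le C_i(1+t)^{-1-i},\quad |m^{(i)}|\le C_i(1+t)^{-2-i},\quad tb(t)\to\mu,\quad t^2m(t)\to m_0.\tag{H}$$

Nascimento and Wirth [NW] developed the linear theory for such coefficients, under an additional integrability condition on the rate of convergence. They showed that decay is governed by a competition between high and low frequencies. The central nonlinear question is how this competition determines the critical power.

Put

$$\delta=(\mu-1)^2-4m_0,\qquad \rho=\tfrac12\operatorname{Re}\sqrt\delta,$$

and let $p_S(d)$ be the positive root of $(d-1)p^2-(d+1)p-2=0$, with $p_S(1)=\infty$. By the *model case* we mean

$$b=\frac{\mu}{1+t},\qquad m=\frac{m_0}{(1+t)^2},\qquad \mu,m_0\ge0,\qquad\alpha=0.$$

In the model case with $\delta\ge0$, the conjecture arising from [DLR, IS, PR] is that the critical exponent is

$$p_c=\max\Big\{p_S(n+\mu),\ 1+\frac{2}{n+\frac{\mu-1}2-\rho}\Big\}.\tag{2}$$

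For $m_0=0$ this equals $\max\{p_S(n+\mu),1+2/n\}$.

### Previous results

Blow-up for $p\le p_c$ in the model case with $\delta\ge0$ is the subject of [W, LTW, IS, TL, PR, PT]. Related results for Tricomi equations with $\delta<0$ are in [MNS]. The open half of the conjecture is global existence. For $m_0=0$ the main results are the following.

- D'Abbicco [D1, D2] treated large $\mu$ and the case $n=1$. The case $n=2$ is treated in [LWY, HLY] and their sequels, and $\mu=2$, $n\le3$ in [DLR].
- For $n\ge3$, He, Sun and Zhang [HSZ] treated $\mu\in(0,1)\cup(1,2)$ and $p_c<p\le\frac{n+\mu+3}{n+\mu-1}$. See also [HL].
- For $n=3$, Li and Yin [LY] completed the range $\mu\ge14/5$ in November 2026. They list $\mu\in\{1\}\cup(2,14/5)$ as open.

With mass, there are sharp results for large $\delta$ and for radial solutions with $\delta=1$ [P]. See also [LG].

For $b=m=0$, global existence in general dimension is due to Georgiev, Lindblad and Sogge [GLS]; see also Tataru [T]. At $p=p_S(n)$, the lifespan upper bound $\exp(C\varepsilon^{-p(p-1)})$ for $n\ge4$ is in [TW]. The matching lower bound was proved for $n\le8$ or radial data [LS]. The survey [WY] calls the sharp lower bounds for $n\ge9$ the last open problem in the Strauss conjecture. The subcritical part was treated in [LZ]. I know of no earlier proof of the critical part.

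### Results

Define

$$\nu=\frac{n-1}2,\qquad \kappa=\frac n2-\rho,\qquad k=\frac{\mu(p-1)}2-\alpha,\qquad A=\nu(p-1)+k-1,$$

$$\gamma_S=1-pA,\qquad \gamma_F=1-A-\kappa(p-1).$$

Then

$$p\gamma_F=\gamma_S+(p-1)(1-\kappa p).\tag{3}$$

If $\alpha=0$ and $\mu,m_0\ge0$, then $\max(\gamma_S,\gamma_F)$ has the sign of $p_c-p$.

A *weak solution* on $[0,T)$ is a distributional solution of the Cauchy problem (1) that lies in $L^p_{\rm loc}([0,T)\times\mathbb R^n)$ and is supported in $|x|\le t+R$. A pair $(j,q)$ is *admissible* if $j$ is an integer and

$$0\le j<p,\qquad 2<q<\frac{2(n+1)}{n-1},\qquad (p-1)\Big(\frac1q-\frac j{n+1}\Big)_+<1-\frac2q.\tag{4}$$

A weak solution is *regular* if, for some admissible pair, it lies in $W^{j,q}((0,T')\times\mathbb R^n)$ for every $T'<T$. We will see that solutions are unique in each such class.

**Theorem 1.** *Assume (H), with arbitrary real $\mu,m_0,\alpha$.*

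*(a) Suppose that $\gamma_S<0$, $\gamma_F<0$, and*

$$(p-1)(n+1-2\lceil p\rceil)<4,\tag{R}$$

$$k\ge0\quad\text{or}\quad(n-1)(p-1)\le4.\tag{W}$$

*Then for small $\varepsilon$ there is a global regular solution. It belongs to $C([0,\infty);H^1)\cap C^1([0,\infty);L^2)$.*

*(b) If $\gamma_S>0$ and $u_0,u_1\ge0$ are not both zero, there is no global weak solution for any $\varepsilon>0$.*

*(c) If $\gamma_F>0$ and $\delta>0$, there are data for which no global regular solution exists for any small $\varepsilon>0$.*

Condition (R) reflects the limited smoothness of $|u|^p$. It holds for **all** $p>1$ if $n\le6$. In higher dimensions it holds for all $p<\frac{n+1}{n-3}$, which goes beyond the energy-critical power, and for all $p>n/2$.

If $\alpha=0$ and $\mu,m_0\ge0$, then (W) is automatic. Also $\rho\le|\mu-1|/2$, so $p_c<\frac{n+3}{n-1}$ for $n\ge2$. Thus **Theorem 1 proves that (2) is the critical exponent in every dimension**. For $n\ge2$ it proves this for all coefficients satisfying (H) and for every sign of $\delta$. Indeed, $\delta\le0$ then gives $\kappa p>1$, so by (3) part (b) covers all $p<p_c$.

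The parameter $\alpha$ allows Tricomi and FLRW-type equations with principal part $\partial_t^2-t^{2\ell}\Delta$, $\ell>-1$. A change of time variable puts them in the form (1) with $\alpha=-2\ell/(1+\ell)$.

Let $T_\varepsilon$ be the supremum of the existence times of weak solutions.

**Theorem 2.** *In the model case let $1<p\le p_c$. Assume $\delta>0$, or $\delta=0$ and $\kappa p>1$. Let $u_0\ge0$ and $0\le u_1+(\frac{\mu-1}2+\rho)u_0\not\equiv0$. Then, as $\varepsilon\to0$:*

| | $p<p_c$ | $p=p_c$ |
|---|---|---|
| $\kappa p>1$ | $T_\varepsilon\asymp\varepsilon^{-p(p-1)/\gamma_S}$ | $\log T_\varepsilon\asymp\varepsilon^{-p(p-1)}$ |
| $\kappa p=1$ | $T_\varepsilon^{\gamma_S}(\log T_\varepsilon)^{p-1}\asymp\varepsilon^{-p(p-1)}$ | $\log T_\varepsilon\asymp\varepsilon^{-(p-1)/2}$ |
| $\kappa p<1$ | $T_\varepsilon\asymp\varepsilon^{-(p-1)/\gamma_F}$ | $\log T_\varepsilon\asymp\varepsilon^{-(p-1)}$ |

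*The lower bounds are attained by regular solutions. They hold for all data, and also for $\delta<0$.*

Several of these upper bounds were known, as were two-sided bounds in special cases. Taking $\mu=m_0=0$ and $p=p_S(n)$ gives $T_\varepsilon\ge\exp(c\varepsilon^{-p(p-1)})$ in every dimension $n\ge2$, for nonradial data.

The theorems do not cover global existence when (R) or (W) fails. They also do not cover blow-up at $p=p_c$ outside Theorem 2, or Fujita-type blow-up when $n=1$ and $\delta\le0$. For the model case with $\delta=0$, the latter is known [PR].

### Method

The main step is a linear estimate between dyadic blocks (Theorem 3), which has the same form in every dimension. Near the light cone it follows from a version of the weighted Strichartz inequality of [GLS, T] with no loss at null infinity. We prove this version by diagonalising the wave propagator between two null cones. A potential of size $t^{-2}$ is then a small perturbation on thin null slabs, however large its coefficient. Away from the cone only the exponent $\kappa$ matters. The nonlinear problem reduces to a discrete inequality, and test functions give its reverse.

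## 2. The linear estimate

Let $\lambda(t)=\exp(\frac12\int_0^tb)$ and $v=\lambda u$. Then (1) becomes

$$Pv:=v_{tt}-\Delta v+Vv=a|v|^p,\qquad V=m-\frac{b'}2-\frac{b^2}4,\quad a=(1+t)^\alpha\lambda^{1-p},$$

with data $\varepsilon(v_0,v_1)=\varepsilon(u_0,u_1+\frac12b(0)u_0)$.

As a function of $\log t$, $tb(t)$ converges and has bounded second derivative. Its first derivative therefore tends to zero, which gives $t^2b'\to-\mu$. Hence, for large $t$,

$$t^2V\to\frac{1-\delta}4,\qquad |V^{(i)}|\lesssim t^{-2-i},\qquad a=t^{-k+o(1)},\qquad |a^{(i)}|\lesssim t^{-i}a.\tag{5}$$

These properties survive a translation of time. In Sections 2–6 we place the data at $t_0=R+2$ and extend $V$ and $a$ smoothly to earlier times. Put $V_*=(1-\delta)/(4t^2)$. In the model case, $V=V_*+O(t^{-3})$ and $a\asymp t^{-k}$.

Let $\mathcal C=\{t-|x|\ge1\}$. For $F$ supported in $\mathcal C$, let $E_VF$ be the solution of $Pv=F$ that vanishes for $t<1$. Partition $\mathcal C$ into blocks

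$$D=D(T,U)=\{T\le t<2T,\ U\le t-|x|<2U\},\qquad 1\le U\le T,$$

where $T$ and $U$ are powers of two. Then $|D|\asymp T^nU$. Write $D'\preceq D$ if $T'\le T$ and $U'\le U$. By finite propagation speed, $E_VF|_D$ depends only on $F$ in the blocks $D'\preceq D$.

Fix $2<q<\frac{2(n+1)}{n-1}$ and a number $s$ with

$$\sigma(q):=(n-1)\Big(\frac12-\frac1q\Big)<s<1.$$

Set

$$[v]_{r,D}=(T^nU)^{-1/r}\|v\|_{L^r(D)},\qquad X_D(v)=T^\nu[v]_{q,D},\qquad Y_D(F)=T^{\nu+1}U[F]_{q',D}.$$

Let $Z$ range over the vector fields $S=t\partial_t+x\cdot\nabla$, $L_i=t\partial_i+x_i\partial_t$ and $x_i\partial_l-x_l\partial_i$. Put $X_D^j(v)=\sum_{|I|\le j}X_D(Z^Iv)$, and define $Y^j_D$ likewise. Finally let

$$g_\theta(x)=x^{-s}\quad(0<x\le1),\qquad g_\theta(x)=x^{-\theta}\quad(x\ge1).$$

**Theorem 3.** *Assume one of the following:*

*(i) $\theta<\min(\kappa,1)$ and $j\ge0$;*

*(ii) $\theta=\kappa<1$, $j=0$, $\delta\neq0$ and $V=V_*+O(t^{-3})$.*

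*Then for $F\in W^{j,q'}_{\rm loc}$ supported in $\mathcal C$,*

$$X^j_D(E_VF)\le C\sum_{D'\preceq D}g_\theta(U/T')\,Y^j_{D'}(F),$$

*with $C$ independent of $D$ and $F$.*

## 3. The free wave equation

**Proposition 4.** *Let $L\ge1$. If $F$ is supported in $D'\preceq D$ and $U\le LT'$, then*

$$X_D(E_0F)\le C_L(T'/U)^sY_{D'}(F).$$

*Proof.* The claim is equivalent to

$$\|1_DE_01_{D'}\|_{L^{q'}\to L^q}\lesssim(T^nU\,T'^nU')^{1/q}(TT')^{-\nu}(T'/U)^s.\tag{6}$$

For $n=1$ it holds because the kernel of $E_0$ is bounded. Let $n\ge2$.

The Riesz distributions $\mathcal R_z=1_{t>0}(t^2-|x|^2)_+^z/\Gamma(z+1)$ continue holomorphically to $\operatorname{Re}z>-\nu-1$, and $E_0$ is convolution with $\frac12\pi^{-\nu}\mathcal R_{-\nu}$ [R]. Since $\nu q/2<\nu+1$, we can choose $\beta\in(0,\nu)$ so close to $\nu$ that

$$\nu q/2<1+\beta,\qquad \nu-2\beta/q<s.\tag{7}$$

**Step 1: a model operator.** For $\omega,\omega'\in S^{n-1}$ put $\Theta=|\omega-\omega'|^2/4$. For $\operatorname{Re}z\ge0$ define

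$$K_z(\zeta,\Theta)=\frac{\zeta^{-\beta}(1-\Theta/\zeta)_+^z}{\Gamma(z+1)},\qquad M_zf(\xi,\omega)=\iint K_z(\xi\xi',\Theta)f(\xi',\omega')\frac{d\xi'}{\xi'}d\omega',$$

acting on $\mathcal L=L^2(\mathbb R_+\times S^{n-1},\frac{d\xi}\xi d\omega)$. The kernel is integrable because $0<\beta<\nu$. After the isometry $\xi'\mapsto1/\xi'$, the operator is a multiplicative convolution.

For $\Lambda=\beta+i\tau$, the beta integral gives

$$\int_0^\infty K_z(\zeta,\Theta)\zeta^{-i\tau}\frac{d\zeta}\zeta=\frac{\Gamma(\Lambda)}{\Gamma(\Lambda+z+1)}\Theta^{-\Lambda}.$$

By the Funk–Hecke formula (see [B]), the kernel $\Theta^{-\Lambda}$ acts on spherical harmonics of degree $\ell$ by the scalar

$$(4\pi)^\nu\frac{\Gamma(\nu-\Lambda)\Gamma(\ell+\Lambda)}{\Gamma(\Lambda)\Gamma(\ell+2\nu-\Lambda)}.$$

The multiplier of $M_z$ is therefore

$$(4\pi)^\nu\,\frac{\Gamma(\nu-\Lambda)}{\Gamma(\Lambda+z+1)}\cdot\frac{\Gamma(\ell+\Lambda)}{\Gamma(\ell+2\nu-\Lambda)}.$$

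For bounded $\operatorname{Re}z$, Stirling's formula bounds the first quotient by $Ce^{\pi|\operatorname{Im}z|}(1+|\tau|)^{\nu-2\beta-1-\operatorname{Re}z}$. It bounds the second by $C(1+\ell+|\tau|)^{2\beta-2\nu}$. The product is at most $Ce^{\pi|\operatorname{Im}z|}(1+|\tau|)^{-\nu-1-\operatorname{Re}z}$. So $M_z$ continues holomorphically to $\operatorname{Re}z>-\nu-1$, with

$$\|M_z\|_{\mathcal L\to\mathcal L}\lesssim e^{\pi|\operatorname{Im}z|}.\tag{8}$$

**Step 2: null cones.** Write $x=r\omega$, $y=t-r$ and $w=t+r$, and use primes for the source point. Then

$$Q:=(t-t')^2-|x-x'|^2=(y-y')(w-w')-4rr'\Theta.$$

The point $(t,x)$ lies in the future of $(t',x')$ exactly when $y\ge y'$, $w\ge w'$ and $Q\ge0$.

Fix the outgoing cone $y'=\text{const}$ and the incoming cone $w=\text{const}$, with $r_0=(w-y')/2>0$. Then $y-y'=2(r_0-r)$ and $w-w'=2(r_0-r')$. For $0<r,r'<r_0$ put

$$\xi=\frac{r_0-r}r,\qquad\xi'=\frac{r_0-r'}{r'}.$$

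We have $|dr|=\frac{r(r_0-r)}{r_0}\frac{|d\xi|}\xi$, and

$$\frac{Q_+^z}{\Gamma(z+1)}=(y-y')^z(w-w')^z(\xi\xi')^\beta K_z(\xi\xi',\Theta).$$

Let $F$ and $G$ be smooth and compactly supported in the interiors of $D'$ and $D$. For $\operatorname{Re}z>0$, Fubini's theorem gives the bilinear identity

$$\langle\mathcal R_z*F,G\rangle=\iint\langle M_zF_z,G_z\rangle\,dy'dw.\tag{9}$$

The integral is over $y'\in[U',2U']$, $w\in[T,4T]$, $y'<w$, and

$$F_z=(w-w')^z\xi'^\beta r'^{2\nu}\frac{r'(r_0-r')}{r_0}F,\qquad G_z=(y-y')^z\xi^\beta r^{2\nu}\frac{r(r_0-r)}{r_0}G.$$

Suppose now only that $d:=\operatorname{Re}z+\beta>-1$. Then

$$\|F_z\|_{\mathcal L}^2\asymp\iint(w-w')_+^{2d+1}\,r'^{2\nu-2\beta}\,\frac{r'}{r_0}\,|F|^2\,r'^{2\nu}dr'd\omega'.$$

Here $r'/r_0\lesssim T'/T$. Indeed, the ratio is always at most $1$, and $r_0\ge T/4$ when $T\ge4T'$. Also $\int_T^{4T}(w-w')_+^{2d+1}dw\lesssim T^{2d+2}$. Hence

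$$\iint\|F_z\|_{\mathcal L}^2\,dy'dw\lesssim T'^{2\nu-2\beta+1}T^{2d+1}\|F\|_2^2.$$

For $G_z$ we use $r/r_0\le1$ and $\int_{U'}^{2U'}(y-y')_+^{2d+1}dy'\lesssim U'U^{2d+1}$. This gives

$$\iint\|G_z\|_{\mathcal L}^2\,dy'dw\lesssim T^{2\nu-2\beta}U'U^{2d+1}\|G\|_2^2.$$

These bounds are locally uniform in $z$. Both sides of (9) are therefore holomorphic in $\operatorname{Re}z>-1-\beta$, and (9) holds there. By (8) and the Cauchy–Schwarz inequality, the operator $\mathcal T_zF=1_D\,\mathcal R_z*(1_{D'}F)$ satisfies

$$\|\mathcal T_z\|_{L^2\to L^2}\lesssim e^{\pi|\operatorname{Im}z|}(TUT'U')^{1/2}(TT')^{\nu+\operatorname{Re}z}(T'/U)^{-\operatorname{Re}z-\beta}.\tag{10}$$

**Step 3: interpolation.** On $\operatorname{Re}z=0$ the kernel is bounded, so $\|\mathcal T_z\|_{L^1\to L^\infty}\lesssim e^{\pi|\operatorname{Im}z|}$. By (7), estimate (10) holds throughout the strip $-\nu q/2\le\operatorname{Re}z\le0$. Stein's interpolation theorem at $z=-\nu$ gives

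$$\|\mathcal T_{-\nu}\|_{L^{q'}\to L^q}\lesssim(TUT'U')^{1/q}(TT')^{2\nu/q-\nu}(T'/U)^{\nu-2\beta/q}.$$

Since $2\nu+1=n$ and $T'/U\ge1/L$, this and (7) imply (6). ∎

## 4. Adding the potential

Hölder's inequality gives, for any function $W$ and measurable set $B$,

$$Y_D(1_BWv)\lesssim\frac UT\,\sup_D|t^2W|\,\Big(\frac{|B\cap D|}{|D|}\Big)^{1-2/q}X_D(1_Bv).\tag{11}$$

**Lemma 5.** *Proposition 4 holds for $E_V$, for any smooth $V(t)$ with $|V|\lesssim t^{-2}$.*

*Proof.* By density we may take $F$ smooth, so that $v=E_VF$ is locally bounded. With $D''$ ranging over the finitely many blocks $D'\preceq D''\preceq D$, set

$$\|v\|_X=\max_{D''}(U''/T')^sX_{D''}(v),\qquad\|G\|_Y=\sum_{D''}(T''/T')^sY_{D''}(G).$$

Proposition 4 gives $\|E_0G\|_X\le C\|G\|_Y$ for $G$ supported in the blocks $\succeq D'$.

Cover $\{0\le t-|x|<2LT'\}$ by the $O(L/h)$ slabs $B_i=\{ihT'\le t-|x|<(i+1)hT'\}$. Then $|B_i\cap D''|/|D''|\lesssim\min(1,hT'/U'')$. Fix $0<d<\min(1-s,1-2/q)$. By (11),

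$$\|1_{B_i}Vv\|_Y\lesssim\sum_{T''\ge T',\ U''\le LT'}\Big(\frac{U''}{T''}\Big)^{1-s}\Big(\frac{hT'}{U''}\Big)^d\|1_{B_i}v\|_X\lesssim h^d\|1_{B_i}v\|_X.$$

Now $v=E_0F-E_0(Vv)$, and only the slabs $B_l$ with $l\le i$ influence $B_i$. Hence

$$\|1_{B_i}v\|_X\le CY_{D'}(F)+Ch^d\sum_{l\le i}\|1_{B_l}v\|_X.$$

Choose $h$ with $Ch^d\le1/2$, absorb the term $l=i$, and use induction on $i$. The number of slabs is independent of $D$ and $D'$, so $\|v\|_X\lesssim Y_{D'}(F)$. ∎

**Lemma 6.** *Theorem 3 holds for $V=V_*$ and $j=0$.*

*Proof.* Take $F$ supported in $D'$. By Lemma 5 we may assume $U\ge8T'$.

We recall the classical form of the fundamental solution. For $t>t'>0$ put $\zeta=Q/(4tt')$. Direct differentiation gives

$$(\Box+V_*)\big[t^{-\nu}G(\zeta)\big]=t^{-\nu-2}\Big[\zeta(1+\zeta)G''+\frac{n+1}2(1+2\zeta)G'+\frac{n^2-\delta}4G\Big].\tag{12}$$

For $n=1$, the function $H(\zeta)={}_2F_1(\frac{1+\sqrt\delta}2,\frac{1-\sqrt\delta}2;1;-\zeta)$ annihilates the bracket and equals $1$ on the characteristics. It is thus the Riemann function, and the fundamental solution is $\frac12H(\zeta)1_{\zeta>0}$.

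For general $n$, write $\chi_+^z=\zeta_+^z/\Gamma(z+1)$ and set

$$G=\tfrac12(4\pi)^{-\nu}\chi_+^{-\nu-1}*(H1_{\zeta>0}).$$

Integration in $x_2,\dots,x_n$ replaces $G$ by $(4\pi tt')^\nu\chi_+^{\nu-1}*G$. So the radial distribution $(tt')^{-\nu}G(\zeta)$ integrates to the one-dimensional fundamental solution. Their spatial Fourier transforms are then the same function of the modulus of the frequency. Hence $(tt')^{-\nu}G(\zeta)$ is the kernel of $E_{V_*}$.

The function $G$ is smooth for $\zeta>0$ and annihilates the bracket in (12) there. This equation has a regular singular point at infinity, with exponents $(-n\pm\sqrt\delta)/2$. Thus, for $\zeta$ bounded away from $0$, we have $|G|\lesssim\zeta^{-\kappa}$, with an extra logarithm if $\delta=0$. In both cases (i) and (ii), $|G|\lesssim\zeta^{-\theta}$.

On $D\times D'$ with $U\ge8T'$ we have $t-t'-|x-x'|\asymp U$ and $t-t'+|x-x'|\asymp T$. Hence $\zeta\asymp U/T'$, and

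$$X_D(E_{V_*}F)\lesssim T'^{-\nu}(U/T')^{-\theta}\|F\|_{L^1}\lesssim(U/T')^{-\theta}Y_{D'}(F).\qquad∎$$

**Proof of Theorem 3.** In case (i), choose $\theta<\theta_1<\min(\kappa,1)$ and let $\|\cdot\|_*$ be the $\ell^\infty$ norm on dyadic sequences. In case (ii), put $\theta_1=\theta$ and let $\|\cdot\|_*$ be the $\ell^1$ norm. For any sequence $\varpi\ge0$ we claim that

$$\sum_{D'\preceq D''\preceq D}g_{\theta_1}\Big(\frac U{T''}\Big)\varpi(T'')\frac{U''}{T''}g_\theta\Big(\frac{U''}{T'}\Big)\lesssim\|\varpi\|_*\,g_\theta\Big(\frac U{T'}\Big).\tag{13}$$

Since $s,\theta<1$, the sum in $U''$ is dominated by its last term, $U''=\min(U,T'')$. That term equals $\varpi(T'')g_\theta(U/T')$ times a factor. The factor is $(U/T'')^{1-s}$ if $T''\ge U$, and $(T''/U)^{\theta_1-\theta}$ if $T''<U$. Summing in $T''$ proves (13).

First let $j=0$. Take $F$ smooth and supported in $D'$, with $Y_{D'}(F)=1$. Then $v=E_VF$ satisfies

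$$v=E_{V_*}F-E_{V_*}\big((V-V_*)v\big).$$

Put $\varpi(T)=\sup_{T\le t<2T}t^2|V-V_*|$. In both cases $\|\varpi1_{T\ge T_0}\|_*\to0$ as $T_0\to\infty$.

Fix $D$, and let $N<\infty$ be the maximum of $X_{D''}(v)/g_\theta(U''/T')$ over $D'\preceq D''\preceq D$. On blocks with $T''<T_0$, this ratio is at most $C(T_0)$, by Lemma 5 with $L=T_0$. Lemma 6 with exponent $\theta_1$, together with (11) and (13), now gives

$$N\le C'(T_0)+C\|\varpi1_{T\ge T_0}\|_*N.$$

Choose $T_0$ large and absorb the last term. Density and summation over $D'$ prove the case $j=0$.

For $j\ge1$, recall that $[\Box,S]=2\Box$ and that the other fields commute with $\Box$. By (5),

$$PZ^Iv=\sum_{|J|\le|I|}c_{IJ}Z^JF+\sum_{|J|<|I|}V_{IJ}Z^Jv,\qquad |V_{IJ}|\lesssim t^{-2}\ \text{ on }\mathcal C.$$

Apply the case $j=0$ with exponent $\theta_1$. The second sum is controlled by (11), induction on $|I|$, and (13) with $\varpi=1$. ∎

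## 5. Reduction to a discrete inequality

In this section $(j,q)$ is admissible and $|a^{(i)}|\lesssim t^{-k-i}$. This bound holds in the model case. In general it holds after an arbitrarily small decrease of $k$, and hence of $A$.

**Lemma 7.** *For $v,\bar v\in W^{j,q}_{\rm loc}$,*

$$Y_D^j(a|v|^p)\lesssim T^{-A}U\,X^j_D(v)^p,$$

$$Y_D(a|v|^p-a|\bar v|^p)\lesssim T^{-A}U\,\big(X^j_D(v)+X^j_D(\bar v)\big)^{p-1}X_D(v-\bar v).$$

*Proof.* Put $\phi(i)=(\frac1q-\frac{j-i}{n+1})_+$. We use a space-time Klainerman–Sobolev inequality on blocks, in the spirit of [MTT]:

$$[Z^Iv]_{r,D}\lesssim\sum_{|J|\le j}[Z^Jv]_{q,D}\qquad\text{if }|I|\le j\text{ and }1/r>\phi(|I|).\tag{14}$$

For $U\le T/4$, the coordinates $(t/T,y/U,\omega)$ identify $D$ with $[1,2)^2\times S^{n-1}$, with comparable normalised measures. We have

$$(t\pm|x|)(\partial_t\pm\partial_{|x|})=S\pm\sum_i\omega_iL_i.$$

So the coordinate derivatives are combinations of the fields $Z$, with coefficients that are uniformly smooth in these coordinates. Thus (14) is Sobolev's inequality on a fixed domain.

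For $U\ge T/2$, the set $T^{-1}D$ is one of two fixed domains with the interior cone property. The fields $Z$ span the tangent space on their closures, so (14) follows again.

Since $j<p$, the chain rule bounds $Z^I(a|v|^p)$, for $|I|\le j$, by a sum of terms

$$t^{-k}|v|^{p-i}\prod_{l=1}^i|Z^{I_l}v|,\qquad i\le j,\quad\sum_l|I_l|\le j.$$

The function $\phi$ is convex and nondecreasing. With (4), this gives

$$(p-i)\phi(0)+\sum_l\phi(|I_l|)\le(p-1)\phi(0)+\frac1q<\frac1{q'}.$$

Hölder's inequality and (14) bound $Y_D$ of each term by $T^{\nu+1-k}U(T^{-\nu}X_D^j(v))^p$. This is the first estimate. The second follows in the same way from $\big||v|^p-|\bar v|^p\big|\le p(|v|+|\bar v|)^{p-1}|v-\bar v|$. ∎

For a positive function $\Phi$ on blocks, define

$$\mathcal N\Phi(T,U)=\sum_{D'\preceq D}g_\theta(U/T')\,T'^{-A}U'\,\Phi(T',U')^p.$$

**Proposition 8.** *Let $\theta$ be as in Theorem 3. There are $C_0,c_0>0$ with the following property. Let $0<\varepsilon\le1$ and $\eta=C_0\varepsilon$, and let $T_*\ge t_0$ be dyadic or infinite. Suppose that on all blocks with $T\le T_*$,*

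$$\Phi\ge\eta U^{-\theta},\qquad\mathcal N\Phi\le c_0\Phi.\tag{15}$$

*Then there is a regular solution for $t_0\le t<2T_*$, and it satisfies $X_D^j(v)\le\Phi(T,U)$.*

*Proof.* We first convert the data into a source. Formal differentiation of the equation determines $\partial_t^iv(t_0)\in C_c^{j+2-i}$ for $i\le j+2$, with norms $O(\varepsilon)$. Whitney's extension theorem and a cutoff give $\tilde v\in C^{j+2}$ with these traces and norm $O(\varepsilon)$. We can take it supported in $\{|x|<R,\ |t-t_0|<1\}\subset\mathcal C$.

The $C^j$ function $P\tilde v-a|\tilde v|^p$ vanishes to order $j$ at $t=t_0$. Hence

$$F_0=1_{t<t_0}(P\tilde v-a|\tilde v|^p)$$

has $W^{j,\infty}$ norm $O(\varepsilon)$ and fixed compact support.

Let $\mathcal B$ be the set of $v\in W^{j,q}_{\rm loc}(\{t<2T_*\})$ such that

- $v=\tilde v$ for $t<t_0$;
- $v$ is supported in $|x|\le R+t-t_0$ for $t>t_0$;
- $X_D^j(v)\le\Phi$ on all blocks with $T\le T_*$.

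For large $C_0$ this set contains $\tilde v$. By weak compactness in $L^q$, it is complete for the metric $\sup_DX_D(v-\bar v)/\Phi$.

Put $\mathcal Sv=E_V(F_0+a|v|^p)$. Then $\mathcal Sv=\tilde v$ for $t<t_0$. Since $\mathcal Sv$ is $C^1$ in time with values in distributions, it has the prescribed data at $t_0$. It therefore has the required support. Theorem 3 and Lemma 7 give

$$X^j_D(\mathcal Sv)\le C\varepsilon U^{-\theta}+C\mathcal N\Phi,$$

and they bound the Lipschitz constant of $\mathcal S$ by $Cc_0$. For $C_0\ge2C$ and $c_0=1/(2C)$, the map $\mathcal S$ is a contraction of $\mathcal B$. Its fixed point is the solution. ∎

**Uniqueness.** Suppose two $W^{j,q}$ solutions with the same data agree up to time $t_1$. On the slab $t_1<t<t_1+h$, Theorem 3 and Hölder's inequality give

$$\|v-\bar v\|_q\le C\big\|(|v|+|\bar v|)^{p-1}\big\|_{q/(q-2)}\|v-\bar v\|_q.$$

The middle norm is finite by (4) and (14), and it tends to zero with $h$. So the solutions agree for as long as both exist.

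**Fixed time intervals.** For fixed finite $T_*$, the function $\Phi=\eta U^{-\theta}$ satisfies (15) when $\varepsilon$ is small. By uniqueness, a regular solution therefore satisfies, for each fixed $t_1$,

$$\iint_{t<t_1}a|v|^p=O(\varepsilon^p).\tag{16}$$

## 6. Global existence and lower bounds

### Choice of exponents

Condition (4) on $q$ is equivalent to

$$\frac{p-1}{p+1}\Big(\frac12-\frac j{n+1}\Big)_+<\frac12-\frac1q<\frac1{n+1}.$$

Such a $q$ exists exactly when $(p-1)(n-1-2j)<4$. We can then take any $s\in(\sigma_j,1)$, by a suitable choice of $q$, where

$$\sigma_j=(n-1)\frac{p-1}{p+1}\Big(\frac12-\frac j{n+1}\Big)_+.$$

Note that $\sigma_0=\frac{A+1-k}{p+1}$, and that $\frac{A+1}{p+1}$ is a strict convex combination of $A$ and $1/p$. Hence

$$k\ge0\ \Longrightarrow\ \sigma_0\le\max(A,1/p),\ \text{ strictly unless }k=0\text{ and }A=1/p.\tag{17}$$

For $j\ge1$ we have $\sigma_j\le\frac{n-1}{n+1}\sigma_0$. If $(n-1)(p-1)\le4$, then $p\sigma_0\le\frac{n+3}{n+1}$, and so $p\sigma_j<1$. Together with (17), this shows

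$$\text{(W) and }j\ge1\ \Longrightarrow\ \sigma_j<\max(A,1/p).\tag{18}$$

Suppose $s<A$ and $\Phi$ depends only on $U$. Then the terms of $\mathcal N\Phi$ with $T'\ge U$ form a decreasing geometric series in $T'$. Therefore

$$\mathcal N\Phi\lesssim U^{-\theta}\sum_{T'\le U}T'^{\theta-A}\sum_{U'\le T'}U'\Phi(U')^p.\tag{19}$$

### Proof of Theorem 1(a)

Take $j=\lceil p\rceil-1\ge1$. Since $\gamma_S<0$, we have $A>1/p$. By (R) and (18), we can choose $q$ and $s$ with $s<A$. All these inequalities are strict, so we may decrease $k$ slightly as in Section 5.

The conditions $\gamma_S<0$ and $\gamma_F<0$ allow us to choose $d$ and $\theta$ with

$$\frac{1-A}{p-1}<d<\theta<\min(A,\kappa,1).$$

Take $\Phi=\eta U^{-d}$. Since $d<A$ and $d<A-1+dp$,

$$T'^{-A}\sum_{U'\le T'}U'^{1-dp}\lesssim T'^{-d}.$$

By (19), $\mathcal N\Phi\lesssim\eta^{p-1}\Phi$. So (15) holds with $T_*=\infty$ for small $\varepsilon$.

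Finally, $a|v|^p\in W^{1,q'}_{\rm loc}\subset L^2_{\rm loc}$. The linear energy estimate gives the stated continuity in $H^1\times L^2$. ∎

### Proof of the lower bounds in Theorem 2

Here $k\ge0$ and $(n-1)(p-1)<4$. We choose the parameters as follows.

- If $\kappa p>1$, take $j=1$ and $1/p<\theta<\min(\kappa,1)$.
- If $\kappa p\le1$, take $j=0$ and $\theta=\kappa$, using Theorem 3(ii).

The exception in (17) does not arise in the second case. It would force $\mu=0$ and $\nu(p-1)=1+1/p$, and then $\kappa p\ge\nu p>1$. So in both cases $s$ may be any number in $(\sigma_j,1)$, and $\sigma_j<\max(A,1/p)$.

Put $\Sigma(T)=\sum_{U\le T}U^{1-\theta p}$. Below, $M$ is a large fixed constant.

**Case 1: $A\ge1/p$ and $\kappa p\le1$.** Take $s<A$ and $\Phi=\eta U^{-\kappa}$. By (19),

$$\mathcal N\Phi/\Phi\lesssim\eta^{p-1}\sum_{T'\le T_*}T'^{\kappa-A}\Sigma(T').$$

If $\kappa p<1$, the sum is $O(T_*^{\gamma_F})$ for $p<p_c$ and $O(\log T_*)$ for $p=p_c$. If $\kappa p=1$, then $p\le p_c$ forces $A=\kappa$ and $p=p_c$, and the sum is $O(\log^2T_*)$.

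**Case 2: $A\ge1/p$ and $\kappa p>1$.** By (3), $p\le p_c$ forces $A=1/p$ and $p=p_c$. Take $s<A$ and

$$\Phi=\eta U^{-\theta}+M\eta^pU^{-1/p}.$$

The inner sum in (19) is $O(\eta^p+(M\eta^p)^p\log T_*)$. Since $\theta>A$,

$$\mathcal N\Phi/\Phi\lesssim M^{-1}+(M\eta^p)^{p-1}\log T_*.$$

**Case 3: $A<1/p$ and $\kappa p\ge1$.** Take $A<s<1/p\le\theta$, so that $g_\theta(x)\le x^{-s}$. With $\eta_1=M\eta^p\Sigma(T_*)$, put

$$\Phi=\eta U^{-\theta}+\eta_1T^{-A}(T/U)^s.$$

Since $sp<1$, we have $\sum_{U'\le T'}U'\Phi(T',U')^p\lesssim\eta^p\Sigma(T_*)+\eta_1^pT_*^{\gamma_S}$. Summing in $T'$ and using $s>A$ gives

$$\mathcal N\Phi/\Phi\lesssim M^{-1}+\eta_1^{p-1}T_*^{\gamma_S}.$$

Here $\Sigma(T_*)\asymp1$ if $\kappa p>1$, and $\Sigma(T_*)\asymp\log T_*$ if $\kappa p=1$.

**Case 4: $A<1/p$ and $\kappa p<1$.** Take $\kappa<s<1/p$ and $\Phi=\eta T^{-\kappa}(T/U)^s$. Then

$$T'^{-A}\sum_{U'\le T'}U'\Phi(T',U')^p\lesssim\eta^pT'^{\gamma_F-\kappa},\qquad g_\kappa(U/T')\le(T/U)^s(T'/T)^\kappa.$$

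Since $\gamma_F>0$, this gives $\mathcal N\Phi/\Phi\lesssim\eta^{p-1}T_*^{\gamma_F}$.

In each case (15) holds for $T_*$ of the size given in the table, with a small enough constant. Proposition 8 proves the lower bounds. ∎

## 7. Blow-up and upper bounds

We use the test function method, with functions of the kind used in [YZ, TL, ISW]. In this section the data are placed at $t=1$, and $y=t+R-|x|$. Thus $y\ge0$ on the support of $v$. We consider dyadic $T$ such that the solution exists beyond time $4T$.

For smooth $\Psi$ vanishing at late times,

$$\varepsilon J(\Psi)+\iint a|v|^p\Psi=\iint vP\Psi,\qquad J(\Psi)=\int(v_1\Psi-v_0\Psi_t)\big|_{t=1}dx.\tag{20}$$

Define $M(T)$ by $M(T)^p=T^{-n-1}\iint_{T\le t<2T}|v|^p$.

For $T\ge2$, take $\Psi=\chi(t/T)^N$. Here $N\ge2p'$ is an integer, $0\le\chi\in C_c^\infty(1/2,4)$, and $\chi=1$ on $[1,2]$. Then $J(\Psi)=0$ and $|P\Psi|\lesssim T^{-2}\Psi^{1/p}$. Hölder's inequality gives $M(T)\lesssim(T^2a(T))^{-1/(p-1)}$, that is,

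$$T^\nu M(T)\lesssim T^{\frac{A-1}{p-1}+o(1)}.\tag{21}$$

In the model case the $o(1)$ is absent.

Next suppose $P\Psi=0$ and $\Psi\ge0$ for $t\ge T$. Cutting $\Psi$ off between $T$ and $2T$ in (20) gives

$$\varepsilon J(\Psi)+\iint_{t<T}a|v|^p\Psi\le C\iint_{T\le t<2T}|v|\big(T^{-2}\Psi+T^{-1}|\Psi_t|\big).\tag{22}$$

Let $\varphi(x)=\int_{S^{n-1}}e^{x\cdot\omega}d\omega$. It satisfies $\Delta\varphi=\varphi$ and $1\lesssim\varphi\lesssim(1+|x|)^{-\nu}e^{|x|}$.

### Proof of Theorem 1(b)

Since $V\in L^1(1,\infty)$, for large $\xi$ the equation $\psi''+V\psi=\xi^2\psi$ has a Jost solution with

$$\psi=e^{-\xi t}(1+O(1/\xi)),\qquad\psi'=-\xi e^{-\xi t}(1+O(1/\xi)),$$

uniformly in $t\ge1$. Fix $\xi$ large. Then $\Psi=\psi(t)\varphi(\xi x)$ is positive, $P\Psi=0$, and $J(\Psi)>0$.

For $t\asymp T$ we have $\Psi+|\Psi_t|\lesssim T^{-\nu}e^{-\xi y/2}$. By (22), Hölder's inequality and (21),

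$$\varepsilon\lesssim T^{\nu+1/p}M(T)\lesssim T^{-\frac{\gamma_S}{p(p-1)}+o(1)}.$$

This fails for large $T$. ∎

### Proof of Theorem 1(c)

In the variable $\log t$, the equation $\psi''+V\psi=0$ has convergent coefficients. The limiting characteristic roots $\frac12\pm\rho$ are real and distinct. By Perron's theorem there is a solution, positive for $t\ge t_1$, with $t\psi'/\psi\to\frac12-\rho$.

Choose data with $J(\psi)>0$. By (16), for small $\varepsilon$ and $T\ge t_1$, the left side of (22) with $\Psi=\psi$ is at least $\varepsilon J(\psi)/2$. Therefore

$$\varepsilon\lesssim T^{\nu+\kappa+o(1)}M(T)\lesssim T^{-\frac{\gamma_F}{p-1}+o(1)}.$$

This fails for large $T$. ∎

### Proof of the upper bounds in Theorem 2

Now $V=V_*$ and $a=t^{-k}$. Set

$$h(T)=T^{-\nu}\iint_{T\le t<2T}a|v|^p,\qquad B(U)=\varepsilon+\sum_{T'<U}T'^\kappa h(T').$$

We claim that, for $T\ge2$,

$$T^{-A}\sum_{U\le T}U^{1-\kappa p}B(U)^p\ \lesssim\ h(T)\ \lesssim\ T^{\frac{A-1}{p-1}}.\tag{23}$$

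The second inequality is (21). For the first, let $\psi(\tau)=\tau^{1/2}K_\rho(\tau)$, where $K_\rho$ is the modified Bessel function. It is positive and satisfies

$$\tau\psi'\le(\tfrac12-\rho)\psi,\qquad\psi\gtrsim\tau^{1/2-\rho}\ \ (\tau\le1),\qquad\psi+|\psi'|\lesssim e^{-\tau}\ \ (\tau\ge1).$$

The function $\Psi_U=U^{-\nu}\psi(t/U)\varphi(x/U)$ solves $P\Psi_U=0$. The sign conditions on the data give $J(\Psi_U)\gtrsim U^{-\kappa}$. For $t\le U$ we have $\Psi_U\gtrsim t^{-\nu}(t/U)^\kappa$. For $U\le T\le t<2T$ we have

$$\Psi_U+U|\partial_t\Psi_U|\lesssim T^{-\nu}e^{-y/(2U)}.$$

Thus (22) yields

$$U^{-\kappa}B(U)\lesssim\frac1U\int_0^\infty f(y)e^{-y/(2U)}dy,\qquad f(y)=T^{-\nu-1}\int_T^{2T}\!\!\int_{|x|=t+R-y}|v|\,dS\,dt.$$

The right side is bounded by a constant times the Hardy–Littlewood maximal function of $f$ at every point of $[U,2U]$. The maximal theorem and Hölder's inequality give

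$$\sum_{U\le T}U^{1-\kappa p}B(U)^p\lesssim\|f\|_p^p\lesssim T^{\nu p-n}\iint_{T\le t<2T}|v|^p\asymp T^Ah(T).$$

This proves (23).

**The case $p<p_c$.** Using $B\ge\varepsilon$ in (23), we obtain

$$\varepsilon^p\,T^{\gamma_S/(p-1)}\sum_{U\le T}U^{1-\kappa p}\lesssim1.$$

With (3), this gives all three subcritical upper bounds.

**The case $p=p_c$.** Put $x_i=2^{i(1-A)/(p-1)}h(2^i)$. If the solution exists beyond time $2^{I+2}$, then $x_i\lesssim1$ for $1\le i\le I$. The exponent $(1-A)/(p-1)$ equals $1/p$ if $\gamma_S=0$, and it equals $\kappa$ if $\gamma_F=0$.

We use an elementary fact. Let $0<z_1\le\dots\le z_I\lesssim1$, and suppose $z_{i+d}-z_i\gtrsim d^\ell z_i^p$ for a fixed $\ell\in\{1,2\}$. Then the sequence doubles from level $z$ within $O(z^{-(p-1)/\ell})$ steps. Summing over dyadic levels gives $I\lesssim z_1^{-(p-1)/\ell}$.

- If $\kappa p>1$, put $z_i=\varepsilon^p+\sum_{l<i}x_l^p$. In (23), use $B(1)=\varepsilon$ and $B(2U)\ge U^\kappa h(U)$. This gives $x_i\gtrsim z_i$. The fact with $\ell=1$ yields $I\lesssim\varepsilon^{-p(p-1)}$.
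- If $\kappa p<1$, put $z_i=B(2^i)=\varepsilon+\sum_{l<i}x_l$. The term $U=T$ in (23) gives $x_i\gtrsim z_i^p$. The fact with $\ell=1$ yields $I\lesssim\varepsilon^{-(p-1)}$.
- If $\kappa p=1$, take the same $z_i$. Now (23) gives $x_i\gtrsim\sum_{l\le i}z_l^p$. The fact with $\ell=2$ yields $I\lesssim\varepsilon^{-(p-1)/2}$.

These are the three critical upper bounds. ∎

## References

[B] W. Beckner, Sharp Sobolev inequalities on the sphere and the Moser–Trudinger inequality, *Ann. of Math.* 138 (1993).

[D1] M. D'Abbicco, The threshold of effective damping for semilinear wave equations, *Math. Methods Appl. Sci.* 38 (2015).

[D2] M. D'Abbicco, The semilinear Euler–Poisson–Darboux equation: a case of wave with critical dissipation, arXiv:2008.08703.

[DLR] M. D'Abbicco, S. Lucente, M. Reissig, A shift in the Strauss exponent for semilinear wave equations with a not effective damping, *J. Differential Equations* 259 (2015).

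[GLS] V. Georgiev, H. Lindblad, C. Sogge, Weighted Strichartz estimates and global existence for semilinear wave equations, *Amer. J. Math.* 119 (1997).

[HL] D. He, N.-A. Lai, Morawetz type estimate for damped wave equation in $\mathbb R^n$ $(n\ge4)$ and its application, arXiv:2505.05268.

[HLY] D. He, Q. Li, H. Yin, Global small data weak solutions of 2-D semilinear wave equations with scale-invariant damping, II, arXiv:2503.19438.

[HSZ] D. He, Y. Sun, K. Zhang, Global existence for small amplitude semilinear wave equations with time-dependent scale-invariant damping, arXiv:2501.01670.

[IS] M. Ikeda, M. Sobajima, Life-span of solutions to semilinear wave equation with time-dependent critical damping for specially localized initial data, *Math. Ann.* 372 (2018).

[ISW] M. Ikeda, M. Sobajima, K. Wakasa, Blow-up phenomena of semilinear wave equations and their weakly coupled systems, *J. Differential Equations* 267 (2019).

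[LG] Y. Li, F. Guo, Global existence for the semilinear regular Euler–Poisson–Darboux–Tricomi equation, II, arXiv:2610.29623.

[LS] H. Lindblad, C. Sogge, Long-time existence for small amplitude semilinear wave equations, *Amer. J. Math.* 118 (1996).

[LTW] N.-A. Lai, H. Takamura, K. Wakasa, Blow-up for semilinear wave equations with the scale invariant damping and super-Fujita exponent, *J. Differential Equations* 263 (2017).

[LWY] Q. Li, D. Wang, H. Yin, Global small data weak solutions of 2-D semilinear wave equations with scale-invariant damping, I, arXiv:2503.18677.

[LY] Q. Li, H. Yin, Global existence of small data solutions to 3-D semilinear Euler–Poisson–Darboux equations, arXiv:2607.04575; Part II, arXiv:2611.33968.

[LZ] N.-A. Lai, Y. Zhou, An elementary proof of Strauss conjecture, *J. Funct. Anal.* 267 (2014).

[MNS] D. Marcon, W. N. do Nascimento, M. Santos, Blow-up for a semilinear Tricomi-type equation with scale-invariant mass in the oscillatory regime, arXiv:2605.21769; see also arXiv:2609.28389.

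[MTT] J. Metcalfe, D. Tataru, M. Tohaneanu, Price's law on nonstationary space-times, *Adv. Math.* 230 (2012).

[NW] W. N. do Nascimento, J. Wirth, Wave equations with mass and dissipation, arXiv preprint, August 2014.

[P] A. Palmieri, arXiv:1708.00738 and arXiv:1804.03978.

[PR] A. Palmieri, M. Reissig, Fujita versus Strauss – a never ending story, arXiv:1710.09123.

[PT] A. Palmieri, Z. Tu, Lifespan of semilinear wave equation with scale invariant dissipation and mass and sub-Strauss power nonlinearity, arXiv:1805.06769.

[R] M. Riesz, L'intégrale de Riemann–Liouville et le problème de Cauchy, *Acta Math.* 81 (1949).

[T] D. Tataru, Strichartz estimates in the hyperbolic space and global existence for the semilinear wave equation, *Trans. Amer. Math. Soc.* 353 (2001).

[TL] Z. Tu, J. Lin, arXiv:1709.00866, and *Differential Integral Equations* 32 (2019).

[TW] H. Takamura, K. Wakasa, The sharp upper bound of the lifespan of solutions to critical semilinear wave equations in high dimensions, arXiv:1103.2584.

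[W] Y. Wakasugi, Critical exponent for the semilinear wave equation with scale invariant damping, in *Fourier Analysis*, Birkhäuser, 2014.

[WY] C. Wang, X. Yu, Recent works on the Strauss conjecture, arXiv:1110.4454.

[YZ] B. Yordanov, Q. S. Zhang, Finite time blow up for critical wave equations in high dimensions, *J. Funct. Anal.* 231 (2006).
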